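# Khintchine's and Gallagher's divergence theorems on arbitrary manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the divergence half of Gallagher's multiplicative theorem on every rectifiable subset of $\mathbb R^n$ of positive dimension, with no curvature or Diophantine hypothesis. We also prove its dual form at almost every non-Liouville point of such a set. With the known convergence results, this completes both multiplicative zero–one laws for nondegenerate manifolds. Finally, we show that every $C^2$ manifold, and in particular every affine subspace, is of Khintchine type for divergence.

## 1. Introduction

Throughout, $n\ge2$, $m=n-1$, and $\psi:\mathbb N\to(0,\infty)$ is non-increasing. We write $\|\cdot\|$ for distance to the integer lattice, $|\cdot|$ for the sup norm or Lebesgue measure, and $e(t)=e^{2\pi it}$. For $\mathbf q\in\mathbb Z^n$ put $\Pi_+(\mathbf q)=\prod_i\max(1,|q_i|)$. Given weights $\tau_i>0$ with $\sum\tau_i=1$, define
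$$
\begin{aligned}
S^\times(\psi)&=\{\mathbf x\in\mathbb R^n:\ \|qx_1\|\cdots\|qx_n\|<\psi(q)\text{ for infinitely many }q\in\mathbb N\},\\
L^\times(\psi)&=\{\mathbf x\in\mathbb R^n:\ \|\mathbf q\cdot\mathbf x\|<\psi(\Pi_+(\mathbf q))\text{ for infinitely many }\mathbf q\in\mathbb Z^n\},\\
S_\tau(\psi)&=\{\mathbf x\in\mathbb R^n:\ \|qx_i\|<\psi(q)^{\tau_i}\ (1\le i\le n)\text{ for infinitely many }q\in\mathbb N\}.
\end{aligned}
$$
Gallagher [G] proved that $S^\times(\psi)$ has full measure if
$$\sum_q\psi(q)(\log q)^{n-1}=\infty,\tag{1}$$
and is null otherwise.

Beresnevich, Datta, Ghosh and Ward [BDGW] proved that badly approximable points are null on every $C^2$ manifold. For unequal weights they assume a condition on the tangent spaces. Thus Dirichlet's rate can be improved by an arbitrary constant without using curvature. We show that the full divergence theorems need no curvature either.

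### Previous results

*Multiplicative approximation.* The convergence half of Gallagher's theorem on nondegenerate manifolds was proved in 2026 by Beresnevich, Datta and Yang [BDY], and independently for smooth ones by Chow, Srivastava, Technau and Yu [CSTY]. The divergence half is described in [BDY] as a major open problem. Divergence results were known for certain lines parallel to an axis [BHV, C, CT], for lines in the plane [CYa], and for certain hyperplanes and hypersurfaces of nonvanishing Gaussian curvature, the latter with $n\ge5$ [CYu]. To my knowledge the problem was open for every nondegenerate curve, including the parabola.

*Dual multiplicative approximation.* Bernik, Kleinbock and Margulis [BKM] proved the convergence theorem for $L^\times(\psi)$ on nondegenerate manifolds. The divergence problem was raised in [BBKM, §6]. It is listed as open even for $n=2$ in [BK, §3.1].

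*Khintchine's theorem.* The divergence half is known for nondegenerate manifolds [B, BD], also with weights [BDY]. Ramírez, Simmons and Süess [RSS] conjectured that it holds on all affine subspaces. Partial results appear in [RSS, H].

### New results

Call $E\subset\mathbb R^n$ *$d$-rectifiable* if, up to an $\mathcal H^d$-null set, it is covered by countably many Lipschitz images of $\mathbb R^d$.

**Theorem 1.** *Let $E\subset\mathbb R^n$ be $d$-rectifiable, $1\le d\le n$, and assume (1). Then $\mathcal H^d$-almost every point of $E$ lies in $S^\times(\psi)$.*

For example, on any planar curve of finite length, almost every point satisfies
$$\liminf_{q\to\infty}q(\log q)^2\|qx\|\,\|qy\|=0.$$

Call $\mathbf x$ *non-Liouville* if there is $\kappa$ with $\|\mathbf q\cdot\mathbf x\|\ge(2|\mathbf q|)^{-\kappa}$ for all $\mathbf q\in\mathbb Z^n\setminus\{0\}$.

**Theorem 2.** *Under the same hypotheses, $\mathcal H^d$-almost every non-Liouville point of $E$ lies in $L^\times(\psi)$.*

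On a nondegenerate manifold almost every point is non-Liouville [KM]. If the series (1) converges, both multiplicative sets are null on such a manifold [BDY, Theorem 1.2; BKM]. This gives the following.

**Corollary.** *On every nondegenerate submanifold of $\mathbb R^n$, each of $S^\times(\psi)$ and $L^\times(\psi)$ has full measure if (1) holds, and is null otherwise.*

**Theorem 3.** *Let $\mathcal M\subset\mathbb R^n$ be a $C^k$ submanifold of positive dimension, with $k\ge2$. Assume one of the following:*

*(a) $k>\max_{i,j}\tau_i/\tau_j$;*

*(b) at almost every point of $\mathcal M$, some coordinate axis of maximal weight is not orthogonal to the tangent space.*

*If $\sum\psi(q)=\infty$, then almost every point of $\mathcal M$ lies in $S_\tau(\psi)$.*

For equal weights, (a) covers every $C^2$ manifold, which proves the conjecture of [RSS]. For arbitrary weights it covers every $C^\infty$ manifold. Taking $\psi(q)=1/(q\log 2q)$ recovers the theorem of [BDGW] on real manifolds.

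### Method

For Theorem 1 we use only approximations in which one coordinate has error $Q^{-1+O(c)}$ and the others have error $Q^{-O(c)}$, with $c$ small. These already supply the factor $(\log Q)^{n-1}$. At this precision a Lipschitz graph is locally indistinguishable from a line parallel to an axis. Overlaps are then controlled by exponential sums over integer matrices of small determinant. Cancellation fails only near rational hyperplanes. Two such hyperplanes force a good approximation outright, and a single one can be treated explicitly.

The use of Fourier modes and Kloosterman sums is inspired by work of Strömbergsson, and of Strömbergsson with Vishe and Södergren, on $\mathrm{SL}_2\ltimes(\mathbb R^2)^k$; see [S, SV]. Chow and Yang [CYa] applied such equidistribution to lines. The comparison with Lebesgue measure in §5 is in the spirit of [CYu]. The linearised use of Minkowski's theorem in §6 comes from [BLVV, BDGW].

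## 2. An exponential sum

For $M\in\mathbb R^4$ put $\det M=M_1M_4-M_2M_3$.

**Lemma 4.** *Let $H,R\ge2$ and $0<|k|\le H$. Let $W$ be smooth and supported in $[-H,H]^4$, with all derivatives of order at most $10$ bounded by $H$. For $A\in\mathbb R^4$ put*
$$S=\sum_{M\in\mathbb Z^4,\ \det M=k}W(M/R)\,e(A\cdot M).$$

*(i) We have*
$$S\ll H^{O(1)}R^2\sum_{d\ge1}d^{-5/4}\big(1+R\|dA\|/d\big)^{-1/2}.$$

*(ii) If $gA\in\mathbb Z^4$ for a positive integer $g\le H$, then*
$$S=\mathfrak S_k(A)R^2\mathfrak J+O(H^{O(1)}R^{15/8}),\qquad \mathfrak J=\int_{\mathbb R}\int_{\mathbb R^4} W(M)e(t\det M)\,dM\,dt .$$
*Here $\mathfrak S_k(A)$ is independent of $W$ and $R$, $\mathfrak S_1(0)=6/\pi^2$, and for $K\ge1$,*
$$\sum_{0<|k|\le K}\mathfrak S_k(A)\ll K\,1_{A\in\mathbb Z^4}+\log^2 2K.\tag{2}$$

*Proof.* We use Kloosterman's circle method [IK, Ch. 20] and Weil's bound [IK, Ch. 11] in the form $\mathrm{Kl}(k,x;d)\ll_\epsilon (k,d)^{1/2}d^{1/2+\epsilon}$.

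Put $J(t,\zeta)=\int W(M)e(t\det M+\zeta\cdot M)\,dM$. The Fourier transform of $e(t\det M)$ has constant modulus $|t|^{-2}$, so $|J|$ is at most both $\int|W|$ and $|t|^{-2}\int|\widehat W|$. By integration by parts, multiplying $J$ by $\zeta_i/(1+|t|)$ replaces $W$ by a function of the same kind, at the cost of one derivative. Doing this five times gives
$$J(t,\zeta)\ll H^{O(1)}(1+|t|)^{-2}\Big(1+\frac{|\zeta|}{1+|t|}\Big)^{-5}.\tag{3}$$

Detect $\det M=k$ with the Farey dissection of order $C=\lceil R\rceil$. Fix $d\le C$ and $z$. The reduced residues $a$ for which $a/d+z$ lies in the arc about $a/d$ are those whose inverse $\bar a$ lies in a certain interval modulo $d$. This interval is empty if $|z|\ge1/(dC)$ and complete if $|z|<1/(2dC)$. For $V\in\mathbb Z^4$,
$$\sum_{M\bmod d}e\big((a\det M+V\cdot M)/d\big)=d^2e(-\bar a\det V/d).$$
Poisson summation and the substitution $z=t/R^2$ therefore give
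$$S=R^2\sum_{d\le C}d^{-2}\sum_{V\in\mathbb Z^4}\int_{|t|\le R/d}\mathcal K\;e(-kt/R^2)\,J\big(t,R(A-V/d)\big)\,dt.$$
Here $\mathcal K$ is the sum of $e(-(ka+\bar a\det V)/d)$ over the residues just described. Completion and Weil's bound give $\mathcal K\ll Hd^{3/4}$.

In the integral, $\rho=R/(d(1+|t|))\ge1/3$. Hence
$$\sum_V(1+\rho|dA-V|)^{-5}\ll(1+\rho\|dA\|)^{-5}\le(1+|t|)^{1/2}(1+R\|dA\|/d)^{-1/2}.$$
Together with (3), this proves (i).

For (ii), the terms $d>R^{1/2}$ contribute $O(H^{O(1)}R^{15/8})$. For $d\le R^{1/2}$, the same bound holds for the terms $V\ne dA$, since then $|dA-V|\ge1/g$. It also holds for the range $|t|\ge R^{1/2}/4$. In what remains, $\mathcal K$ is complete and $e(-kt/R^2)=1+O(H/R)$. Extending the sum and the integral again gives the formula, with
$$\mathfrak S_k(A)=\sum_{d:\ dA\in\mathbb Z^4}d^{-2}\,\mathrm{Kl}(k,\det(dA);d).$$
In particular $\mathfrak S_1(0)=\sum\mu(d)d^{-2}$.

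The term $d=1$ gives the first term of (2). For $d\ge2$, the sum of the Kloosterman sums over $0<|k|\le K$ is $O(d\log d)$, by summing geometric series in $k$. It is also $O(Kd^{3/4})$ by Weil's bound. Use the first bound for $d\le K^4$ and the second for $d>K^4$. ∎

## 3. Set-up for Theorems 1 and 2

Up to a null set, a $d$-rectifiable set is covered by countably many $d$-dimensional $C^1$ submanifolds [F, 3.2.29]. Each is locally a Lipschitz graph over $d$ of the coordinates. Our sets are Borel and invariant under permutations of coordinates. By Fubini's theorem it suffices to treat
$$\{(x,f(x)):x\in\mathbb R\},\qquad f:\mathbb R\to\mathbb R^m\text{ Lipschitz}.$$

We fix $D$ large in terms of $n$, and then $c>0$ small in terms of $n$ and $D$. Implied constants may depend on $n,D,c$ and the Lipschitz constant. **Exponents written $O(1)$ depend only on $n$.**

### Blocks

Let $N$ run through the powers of $1+c$, and put
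$$Q=2^N,\qquad \mathcal B_N=\{T\in\mathbb Z:N\le T<(1+c)N\}.$$
By (1) and monotonicity, $\sum_T T^m2^T\psi(2^T)=\infty$. So we can choose $0\le\varepsilon_T\le2^T\psi(2^T)$ with
$$\sigma_N:=N^m\sum_{T\in\mathcal B_N}\varepsilon_T\le1,\qquad\sum_N\sigma_N=\infty.$$
Discard all $T$ with $\varepsilon_T<T^{-m-2}$, and then all empty blocks. This preserves divergence. From now on $N$ is large.

In both proofs we assume the theorem fails and find a nonempty compact $Z\subset\mathbb R$ such that
$$\big|\{x:Q^{-3}\le\operatorname{dist}(x,Z)\le Q^{-1}\}\big|\gg_Z\sigma_N\quad\text{for all large }N.\tag{4}$$
This is a contradiction, because these sets lie in a bounded interval and each point belongs to $O(1)$ of them.

By the Borel–Cantelli lemma, almost every $x_0$ satisfies, for all large $N$,
$$q\|qx_0\|\ge Q^{-c}\qquad(1\le q\le Q).\tag{5}$$

### Local coordinates

Fix $x_0$ satisfying (5), and let $P$ be either $Q^c$ or $Q^{cD}$. Put
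$$\ell=P^{-10}/Q,\qquad R=Q\ell^{1/2},\qquad Y=P^{D/10}.$$
Since $c$ is small, $R\ge Y^{10}$. Also $Q\le2^T\le PQ$ for $T\in\mathcal B_N$.

Call a quantity *negligible* if it is $O(P^{O(1)}R^2Y^{-1/4})$. Our main terms will be at least $P^{-O(1)}R^2$, so they dominate negligible terms when $D$ is large.

For $v=(q,p)$ and $v'=(q',p')$ put $\det(v,v')=qp'-q'p$ and
$$z(v)=(z_1,z_2)=\Big(\frac qQ,\ \frac{p-qx_0}{Q\ell}\Big).$$
The lattice $R\,z(\mathbb Z^2)$ is unimodular, and by (5) its nonzero vectors have length at least $1/P$. Choosing a reduced basis gives coordinates $u=\gamma v$, with $\gamma\in\mathrm{SL}_2(\mathbb Z)$, such that
$$z(v)=Bu/R,\qquad |B|,\ |B^{-1}|\ll P.$$

Call a smooth function of $v$, or of $(v,v')$, *tame* if in the $z$-coordinates its support and its derivatives of order at most $10$ are bounded by $O(P^{O(1)})$. The same then holds in the coordinates $u/R$. So Lemma 4 applies to a tame $G(v,v')$, with $M=(u,u')$ and $H=P^{O(1)}$, and the error in (ii) is negligible. If $G$ is supported in $q,q'>0$, then Fourier inversion and the substitution $p=qx$, $p'=q'x'$ give
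$$R^2\mathfrak J=\iiint G\big((q,qx),(q',q'x)\big)\,dq\,dq'\,dx.\tag{6}$$

Fix a smooth $\omega:\mathbb R\to[0,1]$, supported in $[1/4,1]$ and equal to $1$ on $[1/3,2/3]$. For $P^{-6}Q\le X\le PQ$ the function
$$w_X(v)=\omega(q/X)\,\omega\big((p/q-x_0)/\ell\big)=\omega(Qz_1/X)\,\omega(z_2/z_1)$$
is tame, and $\int w_X\asymp\ell X^2$.

### Relations and minor frequencies

Fix $\alpha\in\mathbb R^m$. A *relation* is a nonzero vector $(a,b,h)\in\mathbb Z\times\mathbb Z\times\mathbb Z^m$. Its *value* is $\xi=a+bx_0+h\cdot\alpha$, and its *height* is $\max(Q|\xi|,|b|,|h|)$.

Call $s\in\mathbb Z^m$ *minor* if $0<|s|\le Y$ and no relation $(a,b,ds)$ with $d\in\mathbb N$ has height at most $P^D$.

**Lemma 5.** *Let $G$ be tame and $s,s'\in\mathbb Z^m$. Let $g\le P$ be a positive integer, let $g\mathbb Z^2\subset\Gamma\subset\mathbb Z^2$ be a lattice, and let $\mathcal P$ be the set of primitive vectors of $\Gamma$.*

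*(a) For $0<|k|\le P^{O(1)}$, the sum $\sum_{\det(v,v')=k}G(v,v')e(qs\cdot\alpha+q's'\cdot\alpha)$ over $v,v'\in\mathbb Z^2$ is $O(P^{O(1)}R^2)$. It is negligible if $s$ or $s'$ is minor.*

*(b) The sum $\sum_{v\in\mathcal P}G(v)e(qs\cdot\alpha)$ is $O(P^{O(1)}R^2)$. It is negligible if $s$ is minor.*

*(c) If $\mathcal C\subset\mathbb Z^2$ is a union of classes modulo $g$, then up to a negligible error*
$$\sum_{v\in\mathcal P\cap\mathcal C}G(v)=\varrho\int G,\qquad\varrho=\sum_{l\ge1}\mu(l)\operatorname{dens}(l\Gamma\cap\mathcal C).$$

*Proof.* Write $qs\cdot\alpha=A_s\cdot u$ with $A_s\in\mathbb R^2$. We claim that for minor $s$,
$$\|dA_s\|>Y^2/R\qquad(1\le d\le Y).\tag{7}$$
Otherwise there are integers $a,b$ such that the linear form $dq\,s\cdot\alpha+aq+bp$ has coefficients at most $Y^2/R$ in the coordinates $u$. This form equals $Q\xi z_1+bQ\ell z_2$, where $\xi$ is the value of $(a,b,ds)$. Hence $Q|\xi|+|b|Q\ell\ll PY^2$. The relation then has height $O(P^{11}Y^2)$, which is below $P^D$. This proves (7).

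Part (a) follows from Lemma 4(i), on splitting the sum at $d=Y$.

For (b) and (c), write $1_{\mathcal P}=\sum_l\mu(l)1_{l\Gamma}$ on $\mathbb Z^2\setminus\{0\}$. The $l$-th term contributes $O(P^{O(1)}R^2/l^2)$, so we may restrict to $l\le Y^{1/2}$. Then $lg\le Y$. Comparing the sum over each class modulo $lg$ with an integral proves (c), with a further error $O(P^{O(1)}RY^3)$.

For (b), $1_{l\Gamma}$ is an average of characters $e(A_0\cdot u)$ with $lgA_0\in\mathbb Z^2$. If $s$ is minor, (7) gives $\|A_s+A_0\|\ge Y/R$. Poisson summation then bounds the $l$-th term by $O(P^{O(1)}R^2/Y)$. ∎

## 4. Proof of Theorem 1

Put $\Pi(q,x)=\|qx\|\prod_{i\le m}\|qf_i(x)\|$ and
$$\Omega_N=\{x:\ \Pi(q,x)<\varepsilon_T2^{-T}\text{ for some }T\in\mathcal B_N\text{ and }1\le q\le2^T\}.$$
If $x$ lies in infinitely many $\Omega_N$, then $(x,f(x))\in S^\times(\psi)$. Indeed, either infinitely many different $q$ occur, or $\Pi(q,x)=0$ for some $q$ and hence for all its multiples.

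**Proposition 6.** *Let $N$ be large, and let $x_0\notin\Omega_N$ satisfy (5). For one of the two choices of $P$, the set of $x\in[x_0,x_0+2\ell]$ with $[x-Q^{-3},x+Q^{-3}]\subset\Omega_N$ has measure $\gg\sigma_N\ell$. This is uniform in $x_0$.*

The proposition implies the theorem. If the theorem fails, there is a compact $Z$ of positive measure whose points avoid $\Omega_N$ and satisfy (5) for all $N\ge N_0$. Vitali's lemma gives disjoint intervals $[x_0-2\ell,x_0+2\ell]$ with $x_0\in Z$ and total length $\gg|Z|$. Applying the proposition to each gives (4).

We now prove the proposition, with $\alpha=f(x_0)$.

### Step 1. There is at most one small relation

Since $x_0\notin\Omega_N$, we have $\Pi(q,x_0)\ge Q^{-1-2c}$ for $1\le q\le Q$. For $Q_1\ge Q$ consider the lattice
$$\{(q/Q_1,\ \mathbf p-q(x_0,\alpha)):q\in\mathbb Z,\ \mathbf p\in\mathbb Z^n\}.$$
It has covolume $1/Q_1$, and its nonzero dual vectors are the vectors $(Q_1\xi,b,h)$ given by relations. Let $\lambda_i$ and $\lambda_i^*$ be the successive minima of the lattice and its dual. Minkowski's second theorem and duality give
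$$\lambda_1\cdots\lambda_{n+1}\ll1/Q_1,\qquad\lambda_{n+2-i}\lambda_i^*\gg1.$$
If $\lambda_1<1$ and $Q_1\lambda_1\le Q$, then a shortest vector has $1\le|q|\le Q$, and therefore $\lambda_1^n\ge Q^{-1-2c}$. This has two consequences.

**(A)** *Any two relations of height at most $Q^{1/(8n)}$ are proportional.* Otherwise take $Q_1=Q$. Then $\lambda_1^{n-1}\ll Q^{-1+1/(4n)}$, so $\lambda_1^n\ll Q^{-1-3/(4n-4)}$, a contradiction.

**(B)** *If $P=Q^{cD}$, a relation of height at most $P$ has $|\xi|\ge1/(PQ)$.* Otherwise take $Q_1=P^2Q$. Then $\lambda_1^*\le P$, so $\lambda_1^n\ll1/(PQ)$ and $Q_1\lambda_1\le Q$, a contradiction.

Suppose there is no relation of height at most $Q^{cD}$. Call this **Case I**, and put $P=Q^c$, $g=1$, $h^0=0$.

Otherwise put $P=Q^{cD}$ and fix a primitive relation $(a,b,h)$ of height at most $P$. By (5), $h\ne0$. We may permute the $f_i$, change the sign of $f_m$, and change the sign of the relation. So we may assume
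$$h_m>0,\qquad 1/(PQ)\le\xi\le P/Q.$$
Write $h=gh^0$ with $g\in\mathbb N$ and $h^0$ primitive, and put $\chi(v)=aq+bp$. Since $\gcd(a,b,g)=1$, the form $\chi$ is onto modulo $g$.

**Case II** is when the $T$ with $2^T\xi\ge10$ carry at least half of $\sum_{\mathcal B_N}\varepsilon_T$. Otherwise we are in **Case III**. The numbers $2^T\xi$ below $10$ have sum less than $20$, so in Case III some $T_0\in\mathcal B_N$ satisfies
$$\frac{\varepsilon_{T_0}}{2^{T_0}\xi}\ge\frac1{40}\sum_{T\in\mathcal B_N}\varepsilon_T.$$

In all three cases, every $s\notin\mathbb Zh^0$ with $|s|\le Y$ is minor. In Cases II and III this follows from (A), since $P^D\le Q^{1/(8n)}$.

### Step 2. A counting function

Let $\delta=(\delta_1,\dots,\delta_m)$ run over vectors of powers of $2$ with
$$P^{-5}\le\delta_m\le P^{-4},\qquad P^{-8}\le\delta_i\le P^{-7}\quad(i<m).$$
There are $\gg N^m$ of them. Put $\Delta=\prod\delta_i$. In Cases II and III put $\eta=h_m\delta_m\in[P^{-5},P^{-3}]$. We use indices $\iota=(T,\delta)$ with the following data.

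| Case | $T\in\mathcal B_N$ | $X$ | $\beta$ | $\Gamma$ |
|---|---|---|---|---|
| I | all | $2^T$ | $\Delta$ | $\mathbb Z^2$ |
| II | $2^T\xi\ge10$ | $2^T$ | $\Delta$ | $\mathbb Z^2$ |
| III | $T=T_0$ | $\eta/\xi$ | $\Delta/\eta$ | $\{v:\chi(v)\equiv0\bmod g\}$ |

In every case $P^{-6}Q\le X\le2^T$. Put
$$r=\frac{\varepsilon_T2^{-T}}{2^{m+2}X\Delta},\qquad F(v)=w_X(v)\,\Phi(q\alpha),$$
where $\Phi$ is the $\mathbb Z^m$-periodisation of $\prod_i\omega(\theta_i/\delta_i)$. Then $Q^{-3}\le r\le P^{O(1)}Q^{-2}\le\ell/8$.

The quantity $2^{m+2}rX^2\beta$ equals $\varepsilon_T$ in Cases I and II, and $\varepsilon_T/(2^T\xi)$ in Case III. Hence
$$\mathfrak m:=\sum_\iota rX^2\beta\gg\sigma_N.$$

Let $\mathcal P$ be the set of primitive vectors of $\Gamma$, and define
$$\mathcal N=\sum_\iota\sum_{v\in\mathcal P}F_\iota(v)\,1_{[p/q-r_\iota,\ p/q+r_\iota]}.$$
Suppose $F(v)\ne0$ and $|x-p/q|\le2r$. Then $x\in[x_0,x_0+2\ell]$, and
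$$\|qx\|\le2Xr,\qquad\|qf_i(x)\|\le\delta_i+O(PQ\ell)\le2\delta_i.$$
Thus $x\in\Omega_N$. It therefore suffices to prove $|\{\mathcal N>0\}|\gg\sigma_N\ell$.

In Steps 3–5 we show that for all indices $\iota,\iota'$, with $K=2XX'\max(r,r')\le P^{O(1)}$,
$$\sum_{v\in\mathcal P}F(v)\gg\ell X^2\beta,\tag{8}$$
$$\sum_{\substack{v,v'\in\mathbb Z^2\\0<|\det(v,v')|\le K}}F(v)F'(v')\ll K\ell XX'\beta\beta'.\tag{9}$$

Assume these for now. By (8), $\int\mathcal N\gg\ell\mathfrak m$. For each $v$, only $O(1)$ indices have $F_\iota(v)\ne0$. So the terms with $v=v'$ contribute $O(\int\mathcal N)$ to $\int\mathcal N^2$.

Distinct $v,v'\in\mathcal P$ with $q,q'>0$ are not parallel. If their intervals meet, then $0<|\det(v,v')|\le K$, and the overlap is at most $2\min(r,r')$. So (9) gives
$$\int\mathcal N^2\ll\int\mathcal N+\ell\mathfrak m^2.$$
By Cauchy–Schwarz, $|\{\mathcal N>0\}|\gg\ell\min(\mathfrak m,1)\gg\ell\sigma_N$, as required.

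### Step 3. Removing the minor frequencies

Put
$$F^\sharp(v)=w_X(v)\sum_{s\in\mathbb Zh^0}\widehat\Phi(s)e(qs\cdot\alpha).$$
We have $\widehat\Phi(s)\ll P^{O(1)}(1+|s|)^{-m-1}$, and each omitted frequency is minor or has $|s|>Y$. By Lemma 5(a) and (b), it suffices to prove (8) and (9) with $F^\sharp$ and $F'^\sharp$. (If $K<1$, then (9) is trivial.)

In Case I, $F^\sharp=\widehat\Phi(0)w_X$, and $\widehat\Phi(0)\asymp\Delta$.

In Cases II and III, let $\nu$ be the density of the image of the measure $\prod_i\omega(\theta_i/\delta_i)\,d\theta$ on $\mathbb R^m$ under $\theta\mapsto h\cdot\theta$. Explicitly,
$$\nu(t)=\frac1{h_m}\int\omega\Big(\frac{t-\sum_{i<m}h_i\theta_i}{\eta}\Big)\prod_{i<m}\omega(\theta_i/\delta_i)\,d\theta_i .$$
Here $\sum_{i<m}h_i\theta_i=O(\eta/P)$. Therefore
$$\operatorname{supp}\nu\subset[0,2\eta],\qquad0\le\nu\ll\Delta/\eta,\qquad\nu\gg\Delta/\eta\ \text{ on }[0.4\eta,0.6\eta].$$

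Put $\Xi(v)=q\xi+b(p-qx_0)=Q\xi z_1+bQ\ell z_2$. Then $qh\cdot\alpha=\Xi(v)-\chi(v)$. Since $\widehat\Phi(jh^0)=\widehat\nu(j/g)$, Poisson summation gives
$$F^\sharp(v)=g\sum_{j\equiv\chi(v)\ (\mathrm{mod}\ g)}w_X(v)\,\nu(\Xi(v)-j).\tag{10}$$
On the support of $w_X$ we have $\Xi(q,qx)=q\xi_x$, where
$$\xi_x=\xi+b(x-x_0)=\xi\,(1+O(P^{-8})).$$
So only $0\le j\le2X\xi\le 2P^2$ occur in (10). Each function $w_X\,\nu(\Xi-j)$ is tame.

### Step 4. Cases I and III

In Case III, $X\xi=\eta$, so only $j=0$ occurs and $F^\sharp=g1_\Gamma\,w_X\,\nu(\Xi)$. Moreover $\int w_X\,\nu(\Xi)\gg\ell X^2\beta$. In both cases $\Gamma$ has index $g$, and Lemma 5(c) with $\varrho=6/(\pi^2g)$ gives (8).

In both cases we also have $0\le F^\sharp\ll g\beta1_\Gamma w_X$. By symmetry assume $X\le X'$. Fix $v\in\Gamma$ with $w_X(v)\ne0$, and write $v=lv_0$ with $l\in\mathbb N$ and $v_0\in\mathcal P$.

For $v'\in\Gamma$, the determinant $\det(v,v')$ is a multiple of $lg$, so it takes at most $2K/(lg)$ nonzero values in $[-K,K]$. For each value, the vectors $v'$ form a progression with difference $v_0$. Only $O(lX'/X)$ of them have $0<q'\le X'$. So there are $O(KX'/(gX))$ choices of $v'$ in total.

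Comparison with an integral gives $\sum_{v\in\Gamma}w_X(v)\ll\ell X^2/g$. Hence the sum in (9) is
$$\ll g^2\beta\beta'\cdot\frac{\ell X^2}g\cdot\frac{KX'}{gX}=K\ell XX'\beta\beta'.$$

### Step 5. Case II

Apply Lemma 5(c) to $\mathcal C_j=\{v:\chi(v)\equiv j\bmod g\}$, where $j\ge1$. The density of $l\mathbb Z^2\cap\mathcal C_j$ is $(l,g)/(gl^2)$ if $(l,g)\mid j$, and zero otherwise. With $\varpi$ running over primes, this gives
$$\varrho_j=\frac1g\prod_{\varpi\nmid g}(1-\varpi^{-2})\prod_{\varpi\mid(g,j)}(1-\varpi^{-1})\gg\frac{\varphi(j)}{gj}.$$
For $0.4X\xi\le j\le0.6X\xi$,
$$\int w_X\,\nu(\Xi-j)=\iint\omega\Big(\frac qX\Big)\omega\Big(\frac{x-x_0}\ell\Big)\nu(q\xi_x-j)\,q\,dq\,dx\gg\frac{\ell X\Delta}\xi.$$
Since $X\xi\ge10$, the sum of $\varphi(j)/j$ over these $j$ is $\gg X\xi$. The other terms of (10) are nonnegative, so (8) follows.

For (9), write
$$F^\sharp(v)=\sum_{t\bmod g}e(t\chi(v)/g)\,G_t(v),\qquad G_t=w_X\sum_je(-tj/g)\,\nu(\Xi-j).$$
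The functions $G_t$ are tame, and $|G_t|\le G_0$. The character $e(t\chi/g)$ is trivial only for $t=0$. Also
$$\int G_0(q,qx)\,dq\ll X\xi\cdot\Delta/\xi=X\Delta,$$
and this integral vanishes unless $x\in[x_0,x_0+\ell]$.

Apply Lemma 4(ii), (2) and (6) to each pair $(t,t')$. Up to a negligible error, the sum in (9) is
$$\ll(K+g^2\log^22K)\,\ell XX'\Delta\Delta'.$$
Finally, $g\le P$, while
$$K\ge2(rX^2\,r'X'^2)^{1/2}\gg\Big(\frac{\varepsilon_T\varepsilon_{T'}}{\Delta\Delta'}\Big)^{1/2}\gg P^3.$$
Thus $g^2\log^22K\ll K$, and (9) follows. This proves Proposition 6 and Theorem 1. ∎

## 5. Proof of Theorem 2

Let $\Omega_N^*$ be the set of $x$ such that $\|qx+h\cdot f(x)\|<\varepsilon_T2^{-T}$ for some $T\in\mathcal B_N$ and some $(q,h)\in\mathbb N^n$ with $qh_1\cdots h_m\le2^T$. As before, if $x$ lies in infinitely many $\Omega_N^*$, then $(x,f(x))\in L^\times(\psi)$.

Suppose the theorem fails. Then it fails on a set of positive measure on which the exponent $\kappa$ is fixed. Choose $c$ so that also $cD(\kappa+1)<1$, and put $P=Q^c$. There is a compact $Z$, of positive measure and diameter at most $1/2$, such that for all large $N$ and all $x_0\in Z$:

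- $x_0\notin\Omega_N^*$, and (5) holds;
- $(x_0,f(x_0))$ has no relation of height at most $P^D$.

Put $\psi_T=\varepsilon_T2^{-T}/4$, so that $P^{-2}/Q\le\psi_T\le1/Q$. Fix a smooth $\upsilon:\mathbb R\to[0,1]$ with $\upsilon(0)=0$ and $\upsilon=1$ on $[1,\infty)$. Define
$$\Upsilon(x,\alpha)=\upsilon\Bigg(\sum_{T\in\mathcal B_N}\ \sum_{1\le h_i\le P}\ \sum_{(q_*,p_*)\in\mathbb Z^2}\omega\Big(\frac{q_*h_1\cdots h_m}{2^T}\Big)\,\omega\Big(\frac{p_*-h\cdot\alpha-q_*x}{\psi_T}\Big)\Bigg).$$
Suppose $x_0\in Z$, $x\in[x_0,x_0+2\ell]$ and $\Upsilon(x,f(x_0))>0$. Since $P\ell+PQ^{-2}=o(\psi_T)$, we have $[x-Q^{-3},x+Q^{-3}]\subset\Omega_N^*$. Hence $x$ belongs to the set in (4).

### Step 1. Averaging over $\alpha$

For $T\in\mathcal B_N$ consider the vectors $(q,h)$ with
$$1\le h_i\le P,\qquad\gcd(q,h_1)=1,\qquad2^T/3<qh_1\cdots h_m\le2^{T+1}/3.$$
There are $\asymp2^TN^m$ of them. To each attach the event $-(qx+h\cdot\alpha)\in[\psi_T/3,2\psi_T/3]\bmod1$. Let $\mathcal N(x,\alpha)$ count the events that occur, over all $T\in\mathcal B_N$. If $\mathcal N\ge1$, then $\Upsilon=1$.

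The mean $\mathfrak m=\int_{[0,1]^m}\mathcal N\,d\alpha$ is independent of $x$, and $\mathfrak m\asymp\sigma_N$. The vectors are pairwise non-parallel, so the events are pairwise independent on $\mathbb R^n/\mathbb Z^n$. Thus $\iint\mathcal N^2\le\mathfrak m+\mathfrak m^2\ll\mathfrak m$. By the Markov and Cauchy–Schwarz inequalities, for any $C\ge1$,
$$\overline\Upsilon(x):=\int_{[0,1]^m}\Upsilon(x,\alpha)\,d\alpha\ge\mathfrak m/C\tag{11}$$
outside a set of measure $O(1/C)$ in each unit interval.

### Step 2. Replacing the average by $\alpha=f(x_0)$

For $x_0\in Z$ define the measure
$$\lambda_{x_0}=\sum_{\det(v,v')=1}w_Q(v)w_Q(v')\,\mathrm{Leb}|_{[p/q,\ p/q+Q^{-2}]}.$$
It is supported in $[x_0,x_0+2\ell]$. Its density is at most $4$, because the fractions $p/q$ are $Q^{-2}$-separated and each $v$ has at most four partners $v'$. Its mass is $\asymp\ell$, by Lemma 4(ii) and (6). We claim that
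$$\int\Upsilon(x,f(x_0))\,d\lambda_{x_0}=\int\overline\Upsilon\,d\lambda_{x_0}+O(\ell/P).\tag{12}$$

Take a pair $(v,v')$ in the sum. Write $x=p/q+\zeta/Q^2$ with $\zeta\in[0,1]$, and put $t=q/Q$, $t'=q'/Q$. Since $(0,1)=qv'-q'v$, the vectors $(q_*,p_*-h\cdot\alpha)$ are exactly the vectors $yv+y'v'$ with
$$y\in\mathbb Z+h\cdot\theta,\qquad y'\in\mathbb Z+h\cdot\theta',\qquad\text{where }(\theta,\theta')=(q'\alpha,-q\alpha).$$
In these coordinates,
$$q_*=Q(yt+y't'),\qquad p_*-h\cdot\alpha-q_*x=\frac{y'/t-\zeta(yt+y't')}Q.$$
Substituting gives $\Upsilon(x,\alpha)=U_\zeta(t,t',q'\alpha,-q\alpha)$, where $U_\zeta(t,t',\theta,\theta')$ is smooth, is periodic in $(\theta,\theta')$, and does not depend on $\alpha$. For $t,t'\in[1/5,2]$, only terms with $|y|,|y'|\ll P$ contribute. So the derivatives of $U_\zeta$ of order at most $2m+11$ are $O(P^{O(1)})$, uniformly in $\zeta$.

Expand $U_\zeta$ in a Fourier series in $(\theta,\theta')$. The coefficient at $(s,s')$ becomes tame when multiplied by $(1+|s|+|s'|)^{2m+1}w_Q(v)w_Q(v')$.

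Call $\alpha$ *generic* if every $s$ with $0<|s|\le Y$ is minor. For generic $\alpha$, Lemma 5(a) shows that the nonzero frequencies make a negligible total contribution to the sum over $(v,v')$. Now integrate in $\zeta$, using $dx=Q^{-2}d\zeta$ and $Q^{-2}R^2=\ell$. We find that, up to $O(\ell/P)$, the integral $\int\Upsilon(x,\alpha)\,d\lambda_{x_0}$ has the same value for all generic $\alpha$.

The point $f(x_0)$ is generic. A non-generic $\alpha$ satisfies $\|bx_0+h\cdot\alpha\|\le P^D/Q$ for some $|b|,|h|\le P^D$ with $h\ne0$. So the non-generic $\alpha\in[0,1]^m$ have measure $\ll P^{D(n+1)}/Q\le1/P$. Averaging over $\alpha$ proves (12).

### Step 3. Conclusion

Choose disjoint intervals $[x_0-2\ell,x_0+2\ell]$ with $x_0\in Z$ and total length $\gg|Z|$. Let $\lambda$ be the sum of the corresponding measures $\lambda_{x_0}$. It has density at most $4$ and mass $\gg|Z|$, and it is supported in a unit interval.

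If $C$ is large in terms of $|Z|$, then (11) holds on a set carrying half the mass of $\lambda$. Hence $\int\overline\Upsilon\,d\lambda\gg_Z\sigma_N$. The errors in (12) add up to $O(1/P)=o(\sigma_N)$. Therefore
$$\sum_{x_0}\int\Upsilon(x,f(x_0))\,d\lambda_{x_0}\gg_Z\sigma_N.$$
Since $0\le\Upsilon\le1$ and $\lambda$ has bounded density, this gives (4). ∎

## 6. Proof of Theorem 3

This section is independent of §§2–5. Suppose the theorem fails.

**Reduction to a curve.** In case (b), use a coordinate of maximal weight as one of the local parameters, and freeze the others. In case (a), foliate locally by regular $C^k$ curves. At each point, take as parameter a coordinate of largest weight among those with nonzero derivative along the curve.

After applying Fubini's theorem and relabelling, we obtain a compact interval $J$, a $C^k$ map $f:J\to\mathbb R^n$ with $f_1(x)=x$, and a compact perfect set $Z\subset\operatorname{int}J$ of positive measure, such that
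$$f(Z)\cap S_\tau(\psi)=\varnothing,\qquad f_i'=0\text{ on }Z\text{ whenever }\tau_i>\tau_1.$$
Indices with $\tau_i>\tau_1$ occur only in case (a). For them, all derivatives of $f_i$ of orders $1,\dots,k$ vanish on $Z$, because $Z$ is perfect. So
$$|f_i(y)-f_i(x)|\ll|y-x|^k\qquad(x\in Z,\ y\in J,\ \tau_i>\tau_1).\tag{13}$$

**Scales.** Put $\varepsilon_t=\min(1,2^t\psi(2^t))$ for $t\in\mathbb N$, so that $\sum\varepsilon_t=\infty$. Fix a small $\gamma>0$. Keep only those $t$ for which $\varepsilon_t2^{\gamma t}\ge\varepsilon_s2^{\gamma s}$ for all $s<t$. The discarded terms between a kept $t$ and the next kept index have sum $O(\varepsilon_t)$. So the sum over the kept $t$ still diverges. From now on $t$ and $t'$ are large kept indices. Put
$$\psi_{i,t}=(\varepsilon_t2^{-t})^{\tau_i},\qquad\rho_t=4^m\psi_{1,t}/\varepsilon_t.$$
The numbers $\psi_{i,t}$ are non-increasing in $t$, and $\varepsilon_t\gg2^{-\gamma t}$. For small $\gamma$,
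$$\rho_{t'}/\rho_t\le2^{-(\tau_1-\gamma)(t'-t)}\quad(t<t'),\qquad\rho_t^2=o(\psi_{1,t}).\tag{14}$$
In case (a) we also have $\rho_t^k=o(\psi_{i,t})$ for every $i$.

Let $\mathcal I_t$ be the finite family of closed intervals with centre $p/q$ and radius $\rho_t/q$ that meet $Z$ and satisfy
$$1\le q\le2^t,\qquad\|qf_i(p/q)\|\le\psi_{i,t}/2\quad(i\ge2).$$

**The family $\mathcal I_t$ covers $Z$.** Let $x\in Z$. Minkowski's linear forms theorem gives a nonzero integer solution of
$$|q|\le2^t,\qquad|qx-p|<\rho_t,\qquad|qf_i(x)+f_i'(x)(p-qx)-p_i|<\psi_{i,t}/4\quad(i\ge2),$$
because the product of the bounds is $1$. Necessarily $q\ne0$, and we may take $q>0$. Replacing $qf_i(x)+f_i'(x)(p-qx)$ by $qf_i(p/q)$ costs $O(\rho_t^2)$ if $\tau_i\le\tau_1$, and $O(\rho_t^k)$ otherwise, by (13). In both cases the cost is $o(\psi_{i,t})$.

**Cores.** For $I\in\mathcal I_t$, let $I^\circ$ be the concentric interval of length $c_0\varepsilon_t|I|$, where $c_0>0$ is a small constant. Its radius is $c_04^m\psi_{1,t}/q$. Using the Lipschitz bound when $\tau_i\le\tau_1$, and (13) otherwise, we get
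$$\|qf_i(y)\|<\psi_{i,t}\le\psi(q)^{\tau_i}\qquad(y\in I^\circ,\ 1\le i\le n).\tag{15}$$

**Selection.** Call $I\in\mathcal I_t$ *dominant* if no $\tilde I\in\mathcal I_t$ with $|\tilde I|>2|I|$ has $3\tilde I\cap I\ne\varnothing$. Starting from any $I$ and passing repeatedly to such an $\tilde I$, we reach a dominant interval $I^*$. Summing a geometric series shows $I\subset8I^*$.

Choose disjoint dominant intervals greedily, longest first. This gives a disjoint family $\mathcal G_t$ whose tenfold dilates cover $Z$. Hence
$$A_t=\bigcup_{I\in\mathcal G_t}I^\circ\quad\text{satisfies}\quad|A_t|\asymp\varepsilon_t.$$

**Overlaps.** Let $t<t'$, and suppose that $I'\in\mathcal I_{t'}$, with denominator $q'$, meets $I\in\mathcal G_t$. Pick $z\in I'\cap Z$. Then $z$ lies in some $\tilde I\in\mathcal I_t$ of radius at least $\rho_t/q'$. Indeed, if $q'\le2^t$, use the same fraction as for $I'$. If $q'>2^t$, any member of $\mathcal I_t$ containing $z$ will do.

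Now $3\tilde I$ contains $I'$, so it meets $I$. Dominance gives $|\tilde I|\le2|I|$, and therefore
$$|I'|\le2(\rho_{t'}/\rho_t)|I|.$$
So the members of $\mathcal G_{t'}$ that meet $I^\circ$ have total length at most $|I^\circ|+4(\rho_{t'}/\rho_t)|I|$. Summing over $I$,
$$|A_t\cap A_{t'}|\ll\varepsilon_t\varepsilon_{t'}+\varepsilon_{t'}\rho_{t'}/\rho_t.$$
By (14) and the divergence of $\sum\varepsilon_t$, it follows that for large $T$,
$$\sum_{t,t'\le T}|A_t\cap A_{t'}|\ll\Big(\sum_{t\le T}|A_t|\Big)^2.$$
By the divergence Borel–Cantelli lemma, $\limsup A_t$ has positive measure.

Take $y\in\limsup A_t$. Since $Z$ is closed and $\rho_t\to0$, we have $y\in Z$. Either (15) holds for infinitely many different $q$, or $f(y)$ is rational. In both cases $f(y)\in S_\tau(\psi)$, a contradiction. ∎
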